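\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pc}[thm]{Putman's Criterion}
\newtheorem{conjecture}{Conjecture}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\St{{\rm St}}
\def\G{\Gamma}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}

\title[general linear groups over free rings]
{On presentations of general linear groups over free rings and free group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Our purpose is to establish the following result.

\begin{thm}\label{t;main}
Let $R$ be the integral group ring of a nonabelian free group of finite rank, or a free associative ring $\Z\langle x_1,\ldots,x_d\rangle$ with $d\geq 1$. Let $n\geq 2$. Then $\GL_n(R)$ is finitely generated if and only if $n\geq 3$, and it is finitely presented if and only if $n\geq 4$.
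\end{thm}

The proof yields more. For $n\geq3$ the group $\GL_n(R)$ is generated by elementary and diagonal matrices, for $n\geq 4$ it is defined by the standard relations of Section~\ref{sec;notation}, and for no $n\geq2$ is it of type $FP_{n-1}$. In particular, for $n\geq 3$ the noncommutative universal lattice ${\rm EL}_n(\Z\langle x_1,\ldots,x_d\rangle)$ of \cite{EJ} has index $2$ in $\GL_n$, and it is finitely presented exactly when $n\geq4$.

\subsection*{Related results}
Suslin showed that $\SL_n(\Z[t_1,\ldots,t_d])$ is generated by elementary matrices for $n\geq3$ \cite{Su}, and Tulenbaev determined the relations for $n\geq 5$ \cite{Tu}. See \cite{Bh} for recent work on commutative Laurent polynomials. For free rings and free group rings the stable $K$-theory is known \cite{St,Ge,Wa}. Passing to a fixed $n$ ordinarily requires commutativity or a bound on the stable rank, and neither is available here.

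With coefficients in a field, elementary generation goes back to Cohn \cite{Co}, and Silvester found the relations for free algebras \cite{Si}. Krsti\'c-McCool showed that the Steinberg group $\St_n$ of a finitely presented ring is finitely presented for $n\geq4$, and their work also shows that $\GL_3$ of a free ring is not finitely presented \cite{KM}. When the ring $R$ of Theorem~\ref{t;main} is noncommutative, we know of no earlier proof, for any $n\geq3$, that $\GL_n(R)$ is finitely generated or that its elementary subgroup is finitely presented.

Bux-Mohammadi-Wortman showed that $\SL_n(\Z[t])$ is not of type $FP_{n-1}$ \cite{BMW}. Mohammadi-Wortman treated all simple groups of rank $2$ over number fields \cite{MW}, and Gandini all ranks \cite{Ga}. The idea of \cite{MW} is to test a presentation on a Euclidean building: commuting elements give cycles near an orbit, and the unique fillings of these cycles go far from the orbit. We use that idea in Section~\ref{sec;cyc} for the negative half of Theorem~\ref{t;main}. For the positive half we construct noncommutative substitutes for the building, one for the degree and one for each prime, and we use their contractibility to show that the standard relations suffice.

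\section{Notation and the standard relations}\label{sec;notation}

From now on $M$ is a free group or a free monoid of finite rank, and $M^\times$ is its group of units. The trivial monoid is allowed. Let $A$ be a field or a subring of $\Q$, and let $R=AM$. Modules are right modules, and matrices act on ordered bases from the right. We write ${}^gh=ghg^{-1}$ and $[n]=\{1,\ldots,n\}$.

The Steinberg group $\St_n(R)$ has generators $x_{ij}(r)$, for $i\neq j$ and $r\in R$, and relations
\begin{gather*}
x_{ij}(r)x_{ij}(s)=x_{ij}(r+s),\qquad
[x_{ij}(r),x_{jl}(s)]=x_{il}(rs)\quad(i\neq l),\\
[x_{ij}(r),x_{lm}(s)]=1\quad(j\neq l,\ i\neq m).
\end{gather*}
A \emph{monomial matrix} will always have its nonzero entries in $A^\times M^\times$. These matrices form a group $W(R)$ that acts on $\St_n(R)$. Since $A$ is Euclidean, $\St_n(A)\rtimes W(A)$ maps onto $\GL_n(A)$. Define $\Sigma_n(R)$ to be the quotient of $\St_n(R)\rtimes W(R)$ by the normal closure of the kernel of this map. We call the relations of $\Sigma_n(R)$ the \emph{standard relations}. Note that $\Sigma_n(A)=\GL_n(A)$.

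Each element of $\Sigma_n(R)$ has a matrix in $\GL_n(R)$. Elementary, monomial and constant matrices have canonical lifts to $\Sigma_n(R)$, and a product of $x_{ij}(r)$ with $i<j$ is determined by its matrix. Let $d_i(u)$ be the diagonal matrix with $u\in A^\times M^\times$ in position $i$ and $1$ elsewhere. The $x_{ij}(r)$ and $d_i(u)$ generate $\Sigma_n(R)$, and the word \emph{generator} will refer to them.

\begin{lem}\label{l;short}
The group $\Sigma_n(R)$ is presented on its generators by the Steinberg relations, the relations that define the diagonal group and its action on the $x_{ij}(r)$, and relations that each involve only two indices.
\end{lem}

\begin{proof}
Let $\Sigma'$ be defined by all relations of these kinds that hold in $\Sigma_n(R)$. For $u\in A^\times$ and $i\neq1$, the element $d_i(u)d_1(u)^{-1}$ is a product of elementary generators with indices $1,i$. So a word in constant generators with trivial matrix is equal in $\Sigma'$ to the image of an element of $K_2(n,A)$. Dunwoody proved that $K_2(2,A)\to K_2(n,A)$ is onto when $A$ is Euclidean \cite{Du}. Hence $\GL_n(A)$ maps to $\Sigma'$. In $\Sigma'$ the transposition $(ij)$ acts correctly on $x_{ij},x_{ji},d_i,d_j$ by relations with two indices, and on the other generators by the remaining relations. This gives an inverse to $\Sigma'\to\Sigma_n(R)$.
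\end{proof}

For $S\subseteq[n]$, let $\Sigma_S\leq\Sigma_n(R)$ be generated by the generators with indices in $S$. If $l\notin S$, then $\Sigma_S$ normalizes the \emph{column group} $\prod_i x_{il}(R)$ and the \emph{row group} $\prod_i x_{li}(R)$, and it acts on both through its matrices.

\begin{lem}\label{l;commute}
Let $S_0\subseteq S\subsetneq[n]$ and $g\in\Sigma_S$. If the matrix of $g$ agrees with the identity outside $S_0\times S_0$, then $g$ commutes with $\Sigma_{[n]-S_0}$.
\end{lem}

\begin{proof}
Choose $l\notin S$. Then $g$ commutes with $d_l(u)$, and with $x_{il}(r)$ and $x_{li}(r)$ for $i\notin S_0$. These generate $\Sigma_{[n]-S_0}$.
\end{proof}

\section{Norms on free modules and their stabilizers}\label{sec;norm}

In this section and the next, $k$ is a field and $N=(kM)^n$.

If $M$ is a free monoid, a \emph{profile} is a function on $M$ of the form $f(g)=r+|g|$ with $r\in\mathbb{R}$. If $M$ is a nontrivial free group, a profile is a function $f(g)=r+d(c,g)$, where the \emph{center} $c$ is any point of the Cayley tree, on which $M$ acts freely from the left. We call $r$ the \emph{radius}. In the group case, $f\leq f'$ is equivalent to $r+d(c,c')\leq r'$. In both cases:
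\begin{enumerate}
\item[(P1)] If $f\leq f'$ and $f\neq f'$, then $r<r'$.
\item[(P2)] The function $f^h(g)=f(hg)$ is a profile. This action of $M^\times$ is free and preserves radii.
\item[(P3)] The maximum of two profiles is a profile.
\end{enumerate}
In (P3), if neither profile dominates the other, the new center is the point of $[c,c']$ where the two formulas agree.

Given a basis $e_1,\ldots,e_n$ of $N$ and profiles $f_1,\ldots,f_n$, put $\nu(0)=-\infty$ and
$$\nu\Big(\sum a_{i,g}e_ig\Big)=\max\{\,f_i(g)\mid a_{i,g}\neq0\,\}\qquad(a_{i,g}\in k).$$
Such a function $\nu$ is a \emph{norm}, and the basis \emph{splits} $\nu$. For any nonzero $v\in N$, the function $f_v(g)=\nu(vg)$ is the maximum of the $f_i^h$ over the terms $e_ih$ of $v$. It is therefore a profile, and we speak of the radius and center of $v$. Two profiles have bounded difference, so two norms do as well.

Nonzero vectors $v_1,\ldots,v_m$ are \emph{orthogonal} if the norm of every $k$-linear combination of the $v_ig$ is the largest norm of its terms. Orthogonal vectors are independent over $kM$, and a basis splits $\nu$ exactly when it is orthogonal.

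The next lemma is a form of Cohn's weak algorithm \cite{Co}. The use of the tree follows Hog-Angeloni \cite{HA}.

\begin{lem}\label{l;weak}
Let $\nu$ be a norm. By elementary moves $v_i\mapsto v_i+v_jr$, any finite tuple in $N$ can be changed to one whose nonzero members are orthogonal.
\end{lem}

\begin{proof}
The values of $\nu$ lie in finitely many cosets of $\Z$. Hence the radii of nonzero vectors lie in finitely many cosets of $\frac12\Z$: in the group case, twice the radius of $v$ is $f_v(g)+f_v(g')-1$ for an edge $[g,g']$ containing the center. The radii are bounded below by (P1). So it is enough to show that, in a tuple of nonzero vectors that is not orthogonal, some member can be killed or have its radius lowered.

There are terms $u_l=a_lv_{i_l}g_l$, with distinct pairs $(i_l,g_l)$ and with a common norm $\lambda$, such that $\nu(\sum u_l)<\lambda$. Fix a basis $e_1,\ldots,e_n$ that splits $\nu$, and call the $e_jh$ monomials.

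In the monoid case, let $g_1$ be the shortest of the $g_l$. Apply the $k$-linear map that sends $e_jhg_1$ to $e_jh$ and kills the other monomials. It lowers norms by at least $|g_1|$. It sends $u_l$ to $a_lv_{i_l}h_l$ if $g_l=h_lg_1$, and to $0$ otherwise. If $i_l=i_1$ then $|g_l|=|g_1|$. So we obtain a vector $a_1v_{i_1}+\sum_{j\neq i_1}v_jr_j$ of norm less than $\nu(v_{i_1})$.

In the group case, let $c_l$ be the center of $u_l$, and let $c_1$ be the nearest of these to $1$. Suppose that a monomial with norm $\lambda$ and center $c$ occurs in $u_l$. Its profile is at most $f_{u_l}$, with equality at $1$, which forces $c_l\in[1,c]$. Thus $c_1\in[1,c]$ if and only if $c_1\in[1,c_l]$. Let $u$ be the sum of those $u_l$ with $c_1\in[1,c_l]$. They share no monomial of norm $\lambda$ with the other terms, so $\nu(u)<\lambda$. Their profiles are at most $f_{u_1}$. By (P1), either $u=0$ or $u$ has smaller radius than $u_1$. By (P1) and (P2), the only one of these terms with $i_l=i_1$ is $u_1$. So we may replace $v_{i_1}$ by $a_1^{-1}ug_1^{-1}$.
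\end{proof}

\begin{lem}\label{l;max}
\emph{(a)} If $\phi:N\to N'$ is a map of free $kM$-modules of finite rank, then any basis of $N$ can be changed by elementary moves so that part of it is a basis of $\ker\phi$.

\emph{(b)} The maximum of two norms on $N$ is a norm.
\end{lem}

\begin{proof}
Apply Lemma~\ref{l;weak} to the image of a basis of $N$: for (a) under $\phi$, and for (b) under the diagonal map to $N\oplus N$, with one of the two norms on each summand.
\end{proof}

Choose one profile in each $M^\times$-orbit, and order the chosen profiles totally, with smaller radii coming first. A basis that splits $\nu$ is \emph{normal} if its profiles are chosen ones and appear in weakly increasing order. Any basis that splits $\nu$ can be made normal by a monomial matrix.

Let $b$ be normal with profiles $f_1,\ldots,f_n$, and divide $[n]$ into blocks of equal profile. The matrices whose $(i,j)$ entry is a combination of elements $h$ with $f_i^h\leq f_j$ form a ring. By (P1) and (P2) they are block upper triangular, with diagonal blocks over $k$. Those whose diagonal blocks are invertible form a group $P$, which is generated by the elementary and diagonal matrices it contains.

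\begin{lem}\label{l;stab}
The normal bases for $\nu$ are the elements of $bP$. All of them have the profiles $f_1,\ldots,f_n$.
\end{lem}

\begin{proof}
Regarded as automorphisms of $N$ by means of $b$, the elements of $P$ do not increase $\nu$, so they preserve it. Conversely, let $bg$ be normal with profiles $f_j'$. If $g_{ij}\neq0$, then either $f_i$ has smaller radius than $f'_j$, or else $f_i=f_j'$ and $g_{ij}\in k$. The corresponding statement holds for $g^{-1}$. Hence, for each profile, the submatrices of $g$ and $g^{-1}$ belonging to that profile are mutually inverse matrices over $k$. So $f_j'=f_j$ for all $j$, and $g\in P$.
\end{proof}

Lemmas~\ref{l;weak} and~\ref{l;stab} show that $\Sigma_n(kM)\to\GL_n(kM)$ is onto. In particular the units of $kM$ are $k^\times M^\times$.

\section{A contractible complex for $\GL_n(kM)$}\label{sec;field}

\begin{lem}\label{l;contract}
Consider a nonempty set of integer valued functions with pairwise bounded differences, closed under taking maxima and adding integers. Declare the chains $\nu_0\leq\cdots\leq\nu_q\leq\nu_0+1$ to be simplices. The resulting complex is contractible.
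\end{lem}

\begin{proof}
Fix a vertex $\mu$ and put $\psi_j(\nu)=\max(\nu,\mu+j)$. The chains
\begin{equation}\label{e;prism}
\psi_j(\nu_0)\leq\cdots\leq\psi_j(\nu_i)\leq\psi_{j+1}(\nu_i)\leq\cdots\leq\psi_{j+1}(\nu_q)
\end{equation}
are simplices, and they give a homotopy from $\psi_j$ to $\psi_{j+1}$. On a finite subcomplex, $\psi_j$ is the inclusion for $j\ll0$ and is constant for $j\gg0$.
\end{proof}

Let $\cN$ be the complex formed by the norms that are integer valued on $N-\{0\}$. It is contractible, and so is the \emph{apartment} formed by the vertices that a given basis splits. For a simplex $\sigma$ with vertices $\nu_0\leq\cdots\leq\nu_q$, put
$$\nu_\sigma=\max_i\big(\nu_i-\tfrac{i}{q+1}\big),\qquad\text{so that}\qquad \nu_i=\big\lfloor\nu_\sigma+\tfrac{i}{q+1}\big\rfloor .$$
By Lemma~\ref{l;max}, $\nu_\sigma$ is a norm. A basis splits $\nu_\sigma$ if and only if it splits every $\nu_i$, and we then say that it splits $\sigma$.

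For free monoids the next lemma is Silvester's theorem \cite{Si}. The proof is in the spirit of \cite{So}.

\begin{lem}\label{l;field}
The map $\Sigma_n(kM)\to\GL_n(kM)$ is an isomorphism for all $n$.
\end{lem}

\begin{proof}
Identify matrices with bases. For a simplex $\sigma$, form a graph whose vertices are the $s\in\Sigma_n(kM)$ whose matrix splits $\sigma$, joining vertices $s$ and $sy$ when $y$ is elementary or monomial. We claim that each component maps bijectively onto the set of bases that split $\sigma$. It maps onto that set by Lemma~\ref{l;stab}.

Consider a path whose two ends lie over the same normal basis $b$. Moving monomial matrices to the right, we may assume that it is labelled $y_1\cdots y_mw$, with $y_l$ elementary and $w$ monomial. Each $y_l$ changes one basis vector and does not decrease its profile. All bases that split $\sigma$ have the same radii, counted with multiplicity, so the profile is unchanged by (P1). Inductively each $by_1\cdots y_l$ is normal and $y_l\in P$. The Steinberg relations give $y_1\cdots y_m=uh$, where $u$ is a product of elementary generators above the diagonal blocks and $h\in\GL_n(k)$ is block diagonal. Since $uhw$ has trivial matrix, $u=1$ and $w$ is constant. Hence $uhw=1$, proving the claim.

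The components are thus the sheets of a covering of $\cN$, and this covering is trivial. Choose a section. Since apartments are connected, it assigns to each basis $b$ a single lift $\tilde b$, and we may assume that $\tilde 1=1$. If $y$ is elementary or monomial, then $b$ and $by$ split a common vertex: for $y=x_{ij}(r)$, give the $j$-th vector of $b$ a large radius. So $\widetilde{by}=\tilde by$, and every element of $\Sigma_n(kM)$ is the chosen lift of its matrix.
\end{proof}

Let $\cF$ be the complex whose simplices are the sets $\{v_1kM,\ldots,v_jkM\}$, where $v_1,\ldots,v_j$ is part of a basis of $N$.

\begin{lem}\label{l;frames}
The complex $\cF$ is $(n-2)$-connected.
\end{lem}

\begin{proof}
Call simplices $\sigma$ of $\cN$ and $\tau$ of $\cF$ \emph{related} if $\tau$ comes from a basis that splits $\sigma$. Let $\cF_\sigma$ and $\cN_\tau$ be the subcomplexes of simplices related to $\sigma$ and to $\tau$. We show that $\cF_\sigma$ is $(n-2)$-connected and that $\cN_\tau$ is contractible. The lemma then follows from Quillen's fiber lemma \cite{Qu2}, applied to the two projections from the poset of related pairs.

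By Lemma~\ref{l;stab}, a vertex of $\cF_\sigma$ is spanned by a column of a matrix in $P$, and this column is unique up to $k^\times$. Its part in the diagonal block is a nonzero vector of $k^n$. Vertices span a simplex exactly when these vectors are independent. So $\cF_\sigma$ is the independence complex of a matroid of rank $n$, and it is $(n-2)$-connected \cite{Bj}.

Let $V$ be the span of $\tau$. Fix a basis $b_0$ extending $\tau$, let $C_0$ be spanned by its other members, and let $\mu$ be an integer valued norm on $C_0\cong N/V$ that they split. Regard $\mu$ as a function on $N$ and put $\psi_j(\nu)=\max(\nu,\mu+j)$. The vertices of a simplex of $\cN_\tau$ are orthogonal sums for a common decomposition $N=V\oplus C$ with $C$ free. The same is true of the chains~\eqref{e;prism}. Restricted to $C$, such a chain is a simplex of norms on $C$, so some basis of $C$ splits it. Hence the chains~\eqref{e;prism} lie in $\cN_\tau$. Once $j$ is so large that $\nu\leq\mu+j$ on $C_0$, we have
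$$\psi_j(\nu)(v+c)=\max(\nu(v),\mu(c)+j)\qquad(v\in V,\ c\in C_0).$$
So any finite subcomplex can be deformed within $\cN_\tau$ into the apartment of $b_0$.
\end{proof}

\section{Generators and relations for a congruence subgroup}\label{sec;cong}

We will descend from $\Q M$ to $\Z M$ one prime at a time, as Seshadri and Bass did for projective modules \cite{Ba}. Until the end of Section~\ref{sec;descent}, fix $n\geq3$ and a prime $p$, and put
$$A=\Z[1/(p-1)!],\qquad R=AM,\qquad k=A/pA,\qquad \Sigma=\Sigma_n(R).$$
The point of this choice, taken from Tate's computation of $K_2(\Q)$ \cite[\S11]{Mi}, is that $A^\times\to k^\times$ is onto.

Let $K$ be the kernel of $\Sigma\to\GL_n(kM)$, and let $K_S=K\cap\Sigma_S$. A generator is \emph{small} if it lies in $K$. The small generators are the $x_{ij}(a)$ with $a\in pR$ and the $d_i(u)$ with $u\in A^\times\cap(1+pA)$.

For $J\subseteq[n]$, let $\delta_J$ be the diagonal matrix with $p$ in the positions of $J$ and $1$ elsewhere. Let $\Pi_J\leq\Sigma$ consist of the elements whose matrix $g$ satisfies $\delta_J^{-1}g\delta_J\in\GL_n(R)$. Let $U_J$ be generated by the $x_{ij}(r)$ with $i\notin J$ and $j\in J$, and put
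$$Q_J=U_J\rtimes(\Sigma_J\Sigma_{[n]-J}).$$
Every generator over $kM$ lifts to one over $R$, so $Q_J$ maps onto the full block triangular subgroup of $\GL_n(kM)$. Hence $\Pi_J=KQ_J$.

Part (b) below is a variant of a lemma of van der Kallen \cite{vdK}.

\begin{lem}\label{l;gen}
Let $S\subseteq[n]$, and consider only generators with indices in $S$.

\emph{(a)} $K_S$ is the normal closure in $\Sigma_S$ of the small generators.

\emph{(b)} If $|S|\geq3$ and $\emptyset\neq J\subsetneq S$, then $K_S$ lies in the group generated by the small generators and the generators of $U_J$.

\emph{(c)} If $|S|\geq3$ and $J_1\subseteq\cdots\subseteq J_q$, then $\Sigma_S\cap\Pi_{J_1}\cap\cdots\cap\Pi_{J_q}$ is generated by the generators it contains.
\end{lem}

\begin{proof}
Since $\Sigma_S$ is an image of $\Sigma_{|S|}(R)$, we may take $S=[n]$, allowing $n\leq2$ in (a).

(a) The group $\St_n(kM)\rtimes W(kM)$ maps onto the quotient of $\Sigma$ by this normal closure. By the Bruhat decomposition, the kernel of $\St_n(k)\rtimes W(k)\to\GL_n(k)$ is normally generated by the relation equating $x_{12}(1)x_{21}(-1)x_{12}(1)$ with a monomial matrix. That relation holds in $\Sigma$. So $\Sigma_n(kM)$ maps onto the quotient, and Lemma~\ref{l;field} applies.

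(b) Order the indices so that $J$ is a final segment. Let $H_J$ be generated by the $U_J$-conjugates of those small $x_{ij}(a)$ that have exactly one index in $J$. It is normalized by $Q_J$. It contains every small $x_{ij}(a)$, because
$$x_{ij}(a)=[x_{il}(1),x_{lj}(a)]=[x_{il}(a),x_{lj}(1)].$$
Thus $H_J$ is generated by the upper unitriangular conjugates of all small $x_{ij}(a)$, and $H_J=H_{J'}$ for any other proper nonempty final segment $J'$. Such a $J'$ exists as $n\geq3$, and $Q_J$ and $Q_{J'}$ generate $\Sigma$. So $H_J$ is normal. The small $d_i(u)$ are central modulo $H_J$, and (b) follows from (a).

(c) Order the indices so that the $J_j$ are final segments. Modulo $K$ the group is generated by block upper triangular generators. Now apply (b) to any proper nonempty final segment.
\end{proof}

Assume for the rest of this section that $n\geq4$. A \emph{letter} is either a small generator, or an element of some $K_{\{i,j\}}$ labelled with the pair of indices $\{i,j\}$. We attach to $x_{ij}(r)$ the arrow $i\to j$, to $d_i(u)$ no arrow, and to a letter labelled $\{i,j\}$ the arrows $i\to j$ and $j\to i$. A word then determines a directed graph with vertex set $[n]$. The word is \emph{disconnected} if the underlying undirected graph is. It is \emph{reducible} if there is a proper nonempty $J\subset[n]$ that no arrow leaves. A disconnected graph with one arrow added is reducible, and the transitive closure of a reducible graph is reducible.

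We will present $K$ on the letters. (For a different presentation of relative Steinberg groups, see \cite{Vo}.) The tool is the main theorem of \cite{Pu}.

\begin{pc}\label{putman}
Let a group $K$ act on a simply connected simplicial complex, so that the stabilizer of each simplex fixes it pointwise and the quotient is $2$-connected. Then $K$ is the free product of all vertex stabilizers $K_v$, modulo the relations $g_vh_{v'}g_v^{-1}=({}^gh)_{gv'}$ and the relations $g_v=g_{v'}$ for $g$ fixing an edge $\{v,v'\}$. Here $g_v$ denotes $g$ viewed in the factor $K_v$.
\end{pc}

\begin{lem}\label{l;pres}
The letters generate $K$, and the disconnected words that are trivial in $K$ form a set of defining relators.
\end{lem}

\begin{proof}
Let $y$ be a generator and $g$ a letter. Then ${}^yg$ is represented by a word $\phi_y(g)$ in letters, whose indices are among those of $y$ and $g$, and whose arrows lie in the transitive closure of the arrows of $y$ and $g$. Indeed, suppose that $g$ is labelled $\{i,j\}$. If $y$ is elementary with exactly one index in $\{i,j\}$, then ${}^yg$ is $g$ times small generators from a row or column group. For other $y$ it lies in $K_{\{i,j\}}$. If $g$ is a small generator, we use the standard relations, except that a conjugate of $x_{ij}(a)$ by $x_{ji}(r)$ is a letter labelled $\{i,j\}$. By Lemma~\ref{l;gen}(a), each $K_S$ is therefore generated by the letters with indices in $S$.

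Let $\cK$ be the group with the proposed presentation, and let $\partial:\cK\to K$ be the natural surjection. We construct its inverse in four steps.

\smallskip
\emph{A reducible word that is trivial in $K$ is trivial in $\cK$.} Suppose that no arrow leaves $J$. Each letter of the word is a small generator of $U_J$, or has all its indices on one side of $J$. Move the letters of the first kind to the right and collect them. Each relation needed for this involves at most three indices, or says that letters with disjoint indices commute. These relations are disconnected since $n\geq4$. The collected part in $U_J$ has trivial matrix, so it disappears. What remains is a disconnected relator.

\smallskip
\emph{The $\phi_y$ define an action of $\Sigma$ on $\cK$.} Each $\phi_y$ takes disconnected relators to reducible words that are trivial in $K$, so it is an endomorphism of $\cK$. The generators are closed under inversion, so we may write the relators of Lemma~\ref{l;short} as positive words. By the first step, such a relator acts trivially on a letter if the two together have a reducible graph. This is always the case. In a graph that is not reducible every vertex has an incoming and an outgoing arrow. For a Steinberg or diagonal relation, each source and sink of its graph would have to be an index of the letter, and then at most three vertices would meet an arrow. For a relation with two indices, the arrows of the relation and the letter cannot connect four vertices.

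The same reasoning gives two more facts. A transposition acts on a letter by conjugating it and permuting its indices. Also, $\partial\kappa$ acts as conjugation by $\kappa$, first when $\kappa$ is a letter and then for all $\kappa\in\cK$.

\smallskip
\emph{A complex for $K$.} Let $Q^i=Q_{[n]-\{i\}}$, the group generated by the generators with no arrow into $i$. Let $v_i\in\Sigma/Q^1$ be the coset of a permutation taking $1$ to $i$. Its stabilizer is $Q^i$. Let $\widetilde\cF$ be the simplicial complex on $\Sigma/Q^1$ whose maximal simplices are the translates of $\Delta=\{v_1,\ldots,v_n\}$. Reduction modulo $p$ maps $\widetilde\cF$ equivariantly onto $\cF$, and is injective on each simplex. The pointwise stabilizer of $\{v_1,\ldots,v_j\}$ contains the diagonal group and all $x_{il}(r)$ with $l>j$, so it maps onto the corresponding stabilizer in $\GL_n(kM)$. Hence $K\backslash\widetilde\cF=\cF$, which is $2$-connected by Lemma~\ref{l;frames}, and an element of $K$ that preserves a simplex fixes it pointwise.

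A word $y_1\cdots y_m$ in the generators spells a path through the simplices $y_1\cdots y_l\Delta$, so $\widetilde\cF$ is connected. A word in the generators of $Q^i$ spells a path in the star of $v_i$, and the maximal simplices of that star form the orbit $Q^i\Delta$. So every loop is homotopic to one spelled by a word that stabilizes $\Delta$. The stabilizer of $\Delta$ is generated by elements that fix a vertex of $\Delta$, and these are spelled by loops inside stars. We may therefore assume that the word is trivial in $\Sigma$. Each relator of Lemma~\ref{l;short} is a word in the generators of a single $Q^i$. Thus $\widetilde\cF$ is simply connected.

\smallskip
\emph{The inverse.} The group $K\cap Q^i$ is generated by the letters with no arrow into $i$. By the first step, sending each such letter to itself defines a homomorphism $s_i:K\cap Q^i\to\cK$. It is $Q^i$-equivariant, and permutations permute the $s_i$. So the $s_i$ extend to a $\Sigma$-equivariant family of sections $s_v:K_v\to\cK$ of $\partial$. This family respects the conjugation relations of Criterion~\ref{putman}, because $\partial\kappa$ acts as conjugation by $\kappa$.

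For the edge relations, we must show that $s_1(g)=s_2(g)$ when $g\in K\cap Q^1\cap Q^2$. Multiplying by small generators with no arrow into $1$ or $2$, we may assume that the first two rows and columns of the matrix of $g$ are those of the identity. Then $g\in K_{[n]-\{1\}}$, so $s_1(g)$ is a disconnected word. By Lemma~\ref{l;commute}, every generator of $\Sigma_{\{1,2\}}$ commutes with $g$, and by the first step it fixes $s_1(g)$. For the transposition $w=(12)$ we get
$$s_2(g)=s_2({}^wg)={}^ws_1(g)=s_1(g).$$
Criterion~\ref{putman} now gives a homomorphism $K\to\cK$ that sends each letter to itself.
\end{proof}

\section{Conjugation by $\delta_J$}\label{sec;twist}

We continue to assume that $n\geq4$. For a generator $y\in\Pi_J$, let $y^J$ be the generator with matrix $\delta_J^{-1}y\delta_J$. We show that $y\mapsto y^J$ extends to $\Pi_J$. The first step uses a spare index, as in Vaserstein's form of the Whitehead lemma \cite{Va}.

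\begin{lem}\label{l;spare}
Let $J=\{i\}$ and $3\leq|S|<n$. Then $y\mapsto y^J$ extends to a homomorphism $\vartheta_S:\Pi_J\cap\Sigma_S\to\Sigma_S$. It fixes every element with trivial matrix.
\end{lem}

\begin{proof}
If $i\notin S$, take the identity. Otherwise choose $l\notin S$, and let $\epsilon$ be the $i$-th row of the identity matrix. Let $\Pi'$ consist of the $g\in\Pi_J\cap\Sigma_S$ with $\epsilon g\equiv\epsilon$ modulo $p$. By Lemma~\ref{l;gen}(c), it is generated by the generators of $\Pi_J\cap\Sigma_S$ other than the $d_i(u)$ that are not small.

The row $c(g)=(\epsilon g-\epsilon)/p$ satisfies $c(gh)=c(g)h+c(h)$. Hence
$$g\longmapsto x_{il}(-p)\cdot g\prod_{j\in S}x_{lj}\big(c(g)_j\big)\cdot x_{il}(p)$$
is a homomorphism $\Pi'\to\Sigma$. It fixes the generators that do not involve $i$, and on the others it is given by
\begin{gather*}
x_{ji}(r)\mapsto x_{ji}(r)x_{jl}(pr),\qquad x_{ij}(pr)\mapsto x_{lj}(r),\\
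d_i(1+pa)\mapsto x_{li}(a)d_l(1+pa).
\end{gather*}
The last formula is an identity in $\GL_n(A)$. The image therefore lies in the semidirect product of the $i$-th column group with $\Sigma_{S'}$, where $S'=(S-\{i\})\cup\{l\}$. Project to $\Sigma_{S'}$ and conjugate by the transposition $(il)$. This defines $\vartheta_S$ on $\Pi'$, with the required values on generators. An element of $\Sigma_S$ with trivial matrix is central by Lemma~\ref{l;commute}, so each stage of the construction fixes it.

One sees on generators that $\vartheta_S$ commutes with conjugation by every $d_i(u)$, and it fixes those $d_i(u)$ that lie in $\Pi'$. So it extends to $\Pi_J\cap\Sigma_S$.
\end{proof}

\begin{lem}\label{l;twist}
For every $J\subseteq[n]$, the map $y\mapsto y^J$ extends to a homomorphism $\theta_J:\Pi_J\to\Sigma$.
\end{lem}

\begin{proof}
We may assume that $J$ is proper and nonempty. On $Q_J$, multiply the entries of $U_J$ by $p$ and use the identity on the other factor. It is enough to find a homomorphism $\theta:K\to\Sigma$, with the required values on small generators, such that
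\begin{equation}\label{e;equiv}
\theta({}^yg)={}^{y^J}\theta(g)\quad\text{for all $g\in K$ and all generators $y$ of $Q_J$.}
\end{equation}
Indeed, $K\cap Q_J$ is generated by $Q_J$-conjugates of its small generators, by Lemma~\ref{l;gen}(a). So the two maps agree there, and they combine to a homomorphism on $\Pi_J=KQ_J$.

First let $J=\{i\}$. For a letter $g$, put $\theta(g)=\vartheta_S(g)$, where $S$ is a set of three indices containing those of $g$. This is independent of $S$ if $g$ is a generator or does not involve $i$. Suppose that $g$ is labelled $\{i,j\}$. By Lemma~\ref{l;commute}, both $g$ and $\vartheta_S(g)$ commute with $\Sigma_{[n]-\{i,j\}}$. That group contains a transposition taking $S$ to any other choice $S'$, and the transposition intertwines $\vartheta_S$ and $\vartheta_{S'}$. So $\theta(g)$ is well defined, and it commutes with all generators whose indices are disjoint from those of $g$. By Lemma~\ref{l;gen}(c), the $\vartheta_S$ are compatible with restriction, so $\theta(g)=\vartheta_S(g)$ for larger $S$ too.

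Consider a disconnected relator. There is a partition $[n]=S_1\sqcup S_2$ into nonempty sets, with $i\in S_1$, such that the relator is a shuffle of words $g_1$ and $g_2$ with indices in $S_1$ and $S_2$. Since $g_1g_2=1$, the matrix of $g_1$ is trivial. Choose $S\supseteq S_1$ with $3\leq|S|<n$. The image of the relator is $\vartheta_S(g_1)g_2=g_1g_2=1$, by Lemma~\ref{l;spare}. So $\theta$ is a homomorphism by Lemma~\ref{l;pres}. It suffices to check~\eqref{e;equiv} when $g$ is a letter. If $y$ and $g$ involve at most three indices, it holds because $\vartheta_S$ is a homomorphism. Otherwise their indices are disjoint, and both sides equal $\theta(g)$.

Now let $J$ be arbitrary. Choose an ordering of $[n]$ in which $J$ is a final segment, and let $B$ be the intersection of the $\Pi_{J'}$ over all final segments $J'$. Composing the $\theta_{\{i\}}$ for $i\in J$, from the last index to the first, gives a homomorphism $B\to\Sigma$ that takes each generator $y\in B$ to $y^J$. Every such $B$ contains $U_J$ and the small generators. By Lemma~\ref{l;gen}(b), the restriction $\theta$ to $K$ is independent of the ordering. Each generator of $Q_J$ lies in some such $B$, and~\eqref{e;equiv} follows.
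\end{proof}

\section{Descent along a complex of lattices}\label{sec;descent}

We again allow $n=3$. Put $R'=R[1/p]$ and $A'=A[1/p]$. A \emph{lattice} is the $R$-span of a basis of $(R')^n$. Let $\cL$ be the complex whose simplices are the chains of lattices $L_0\supset\cdots\supset L_q\supseteq pL_0$.

\begin{lem}\label{l;lattice}
The complex $\cL$ is contractible. Given a simplex as above, any basis of $L_0$ can be changed by elementary moves to a basis $b$ such that each $L_j$ is spanned by $b\delta_{J_j}$, for some sets $J_1\subseteq\cdots\subseteq J_q$.
\end{lem}

\begin{proof}
Elementary moves over $kM$ lift to $R$. So by Lemma~\ref{l;max}(a), the kernel of a map from a lattice $L$ to a free $kM$-module of finite rank is spanned by $b\delta_J$, for some basis $b$ of $L$ and some $J$. In particular the kernel is a lattice. Now $L\cap p^jL'=L$ for $j\ll0$, and $L\cap p^{j+1}L'$ is the kernel of $L\cap p^jL'\to p^jL'/p^{j+1}L'$. Hence the intersection of two lattices is a lattice, and Lemma~\ref{l;contract} applies to the functions $v\mapsto\min\{j\mid p^jv\in L\}$ on nonzero vectors.

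For the second statement, apply Lemma~\ref{l;max}(a) successively to the maps $L_{j-1}/pL_0\to p^{-1}L_j/L_j$, whose kernels are the $L_j/pL_0$.
\end{proof}

A \emph{marking} is a basis of $(R')^n$, up to multiplying its members by powers of $p$. A marking $\beta$ is \emph{adapted} to a simplex $\sigma$ if each $L\in\sigma$ is spanned by a representative of $\beta$. That representative is unique, and we call it $\beta_L$. A \emph{step} from one adapted marking $\beta$ to another $\beta'$ is allowed if the transition matrices $\beta_L^{-1}\beta'_L$, for $L\in\sigma$, are all elementary or all in $W(R)$. In the second case they are all equal. The canonical lifts of these matrices form an element of $\prod_{L\in\sigma}\Sigma$.

Let $\cG(\sigma)$ be the groupoid whose objects are the adapted markings, and whose morphisms from $\beta$ to $\beta'$ are the elements $(s_L)\in\prod_{L\in\sigma}\Sigma$ obtained by multiplying along sequences of steps. Forgetting coordinates gives a functor to the groupoid of any face. For a vertex $L$, the objects of $\cG(L)$ are the bases of $L$, and the morphisms $b\to b'$ are all $s\in\Sigma$ with $bs=b'$.

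\begin{lem}\label{l;equiv}
For $L\in\sigma$, the functor $\cG(\sigma)\to\cG(L)$ is full and essentially surjective. If $n\geq4$, it is an equivalence.
\end{lem}

\begin{proof}
Replacing $L_0$ by $pL_0$ changes neither the adapted markings nor the transition matrices. So we may assume that $L=L_0$. Essential surjectivity is contained in Lemma~\ref{l;lattice}. Call an adapted marking $\beta$ \emph{standard} if $\beta_{L_j}=\beta_L\delta_{J_j}$ with each $J_j$ a final segment of $[n]$. These segments depend only on $\sigma$, and every object is joined to a standard one by a permutation.

A morphism of $\cG(L)$ between standard markings lies in $\bigcap_j\Pi_{J_j}$. By Lemma~\ref{l;gen}(c) it is a product of generators in that group, and each of them defines a step. So the functor is full.

Let $n\geq4$, and let $(s_{L_j})$ be a morphism between standard markings. Moving monomial matrices to the right, we can write it as a sequence of elementary steps followed by one monomial step. An elementary step does not change the sets $J_j$, as one sees from diagonal entries. So if its coordinate at $L$ is $y$, then its coordinate at $L_j$ is $y^{J_j}$. The final monomial matrix commutes with each $\delta_{J_j}$, so each $\theta_{J_j}$ fixes it. By Lemma~\ref{l;twist}, $s_{L_j}=\theta_{J_j}(s_L)$ for all $j$. So the functor is faithful.
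\end{proof}

\begin{lem}\label{l;descent}
\emph{(a)} An element of $\GL_n(R)$ that lies in the image of $\Sigma_n(R')$ lies in the image of $\Sigma_n(R)$.

\emph{(b)} If $n\geq4$, then $\Sigma_n(R)\to\Sigma_n(R')$ is injective.
\end{lem}

\begin{proof}
We first note that $\Sigma_n(R')$ is the quotient of $\Sigma*_{\GL_n(A)}\GL_n(A')$ by the relations
\begin{equation}\label{e;loc}
d_l(p)^{-1}\,y\,d_l(p)=y^{\{l\}}\qquad\text{for generators $y\in\Pi_{\{l\}}$.}
\end{equation}
Indeed, let $D$ be generated by the $d_l(p)$. Then $W(R')=D\rtimes W(R)$ maps to this quotient. In the quotient, $d\in D$ conjugates $x_{ij}(r)$ by the usual formula whenever both sides are defined over $R$: apply first the factors of $d$ that raise the power of $p$. So for $r\in R'$ we can define $x_{ij}(r)$ unambiguously as a $D$-conjugate of a generator over $R$. These elements are permuted correctly by $W(R')$ and have the right values for $r\in A'$. Finally, every Steinberg relation over $R'$ is $D$-conjugate to one over $R$.

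Let $Y$ be the homotopy colimit of the classifying spaces $B\cG(\sigma)$, formed by gluing the spaces $\sigma\times B\cG(\sigma)$ along the face functors. The base $\cL$ is contractible. By Lemma~\ref{l;equiv}, the components of the fibers form a covering of $\cL$, so $B\cG(L)\to Y$ is bijective on components for each vertex $L$. If $n\geq4$, the gluing maps are homotopy equivalences, and so $B\cG(L)\to Y$ is a homotopy equivalence \cite[\S1]{Qu1}.

A basis $b$ of $(R')^n$ is an object of $\cG(bR^n)$, and so determines a point $o(b)\in Y$. An element $s\in\Sigma$ gives a path from $o(b)$ to $o(bs)$ in that fiber. The marking of $b$ is adapted to the edge $\{bR^n,bd_l(p)R^n\}$, which gives a path from $o(b)$ to $o(bd_l(p))$. Hence $o(1)$ and $o(g)$ are joined in $Y$ for each $g$ in the image of $\Sigma_n(R')$. If also $g\in\GL_n(R)$, they are joined in $B\cG(R^n)$. This proves (a).

Let $n\geq4$. Carry out the construction of $Y$ for the trivial monoid, starting from the $A'$-span of $b$. The resulting space maps to $Y$. It is contractible, because $\Sigma_n(A)=\GL_n(A)$. This gives, for every $h\in\GL_n(A')$, a homotopy class of paths from $o(b)$ to $o(bh)$. These classes are compatible with products, and they agree with the paths above when $h\in\GL_n(A)$ or $h=d_l(p)$. The relation~\eqref{e;loc} is respected as well, since $(y,y^{\{l\}})$ is a step over the edge $\{bR^n,bd_l(p)R^n\}$.

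So each $s\in\Sigma_n(R')$ determines a homotopy class of paths from $o(b)$ to $o(bs)$. If $s\in\Sigma$ becomes trivial in $\Sigma_n(R')$, then its loop in $B\cG(R^n)$ is null-homotopic in $Y$. Therefore $s=1$.
\end{proof}

\section{Cycles in a Euclidean building with distant fillings}\label{sec;cyc}

In this section $M$ is a free group whose basis contains two elements $s$ and $t$. We let $n\geq2$ and $\G=\GL_n(\Z M)$.

Put $O=\Z[s^{\pm1},t]$ and $\cO=\Q(s)[[t]]$. Abelianizing $M$ and sending its other basis elements to $1$ gives a map $\G\to\GL_n(O[t^{-1}])$. Through this map $\G$ acts on the Euclidean building $X$ whose vertices are the homothety classes of $\cO$-lattices in $\Q(s)((t))^n$. It is contractible of dimension $n-1$.

For each prime $p$, put
$$u_p=(p,\,s-1,\,0,\ldots,0)^{\rm T},\qquad v_p=(s-1,\,-p,\,0,\ldots,0),$$
$$g_p=1+u_pt^{-1}v_p,\qquad \Lambda_p=\cO^n+\cO t^{-1}u_p.$$
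Since $v_pu_p=0$, we have $g_p\in\G$. Matrices of this kind were used over commutative rings in \cite{BM} and \cite{Ab}.

\begin{lem}\label{l;orbits}
The vertices $[\Lambda_p]$ lie in pairwise distinct $\G$-orbits.
\end{lem}

\begin{proof}
The isomorphism type of the $O$-module $E(\Lambda)=\Lambda\cap O[t^{-1}]^n$ depends only on the orbit of $[\Lambda]$. As $p$ and $s-1$ have no common factor, $E(\Lambda_p)=O^n+Ot^{-1}u_p$. This module has $n+1$ generators and one relation, whose nonzero coefficients are $p$, $s-1$ and $-t$. So ${\rm Ext}^1_O(E(\Lambda_p),O)=O/(p,s-1,t)$ has order $p$.
\end{proof}

Let $T\cong\Z^{n-2}$ be the group of matrices ${\rm diag}(1,1,t^{m_3},\ldots,t^{m_n})$. It commutes with every $g_p$. Its nontrivial elements translate the standard apartment, so $T$ acts freely on $X$. It acts cocompactly on the wall $H$ of that apartment whose vertex set is $T[\cO^n]$.

In the first two coordinates, $\cO^2$ and $g_p\cO^2$ are distinct sublattices of colength one in $\cO^2+\cO t^{-1}u_p$. These three lattices form a segment in the tree for $\GL_2$. Hence $H$ and $g_pH$ are parallel walls of a $T$-invariant apartment. They bound a $T$-invariant strip $Z_p$ that contains $[\Lambda_p]$.

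\begin{lem}\label{l;neg}
The group $\G$ is not of type $FP_{n-1}$.
\end{lem}

\begin{proof}
We give the chain level form of the filtration argument of \cite{Br} and \cite{MW}, which needs no hypothesis on stabilizers. Suppose that $F_*\to\Z$ is a free $\Z\G$-resolution that is finitely generated in degrees at most $n-1$. Choose a $\G$-equivariant chain map $\varphi:F_*\to C_*(X)$ and a $T$-equivariant chain map $\iota:C_*(H)\to F_*$, both preserving augmentations. Choose a $T$-equivariant chain homotopy from $\varphi\iota$ to the inclusion. There is a $\G$-invariant cocompact subcomplex $X_0\subseteq X$ that contains $H$ and supports both this homotopy and $\varphi(F_j)$ for $j\leq n-1$. It does not depend on $p$.

Since $g_p$ commutes with $T$, the maps $\iota$ and $g_p\iota$ are $T$-equivariantly chain homotopic. It follows that the inclusion $C_*(H)\to C_*(X_0)$ is $T$-equivariantly homotopic, within $C_*(X_0)$, to its translate by $g_p$. So the $(n-2)$-cycle
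$$c_p=[T\backslash g_pH]-[T\backslash H]$$
bounds in $T\backslash X_0$.

The complex $T\backslash X$ has dimension $n-1$, and its homology in that degree is ${\rm H}_{n-1}(\Z^{n-2})=0$. So $c_p$ has just one filling, the fundamental chain of $T\backslash Z_p$. Thus $[\Lambda_p]\in X_0$ for all $p$, contrary to Lemma~\ref{l;orbits}.
\end{proof}

\section{Proof of Theorem~\ref{t;main}}\label{sec;proof}

Write $R=\Z M$ and let $n\geq3$. As $p$ runs through the primes, the rings $A_p=\Z[1/(p-1)!]$ form a chain that begins with $\Z$ and has union $\Q$. The successor of $A_p$ is $A_p[1/p]$. By Lemma~\ref{l;field},
$$\varinjlim\Sigma_n(A_pM)=\Sigma_n(\Q M)=\GL_n(\Q M).$$
So any $g\in\GL_n(R)$ lies in the image of some $\Sigma_n(A_pM)$. By repeated use of Lemma~\ref{l;descent}(a), it lies in the image of $\Sigma_n(R)$. Thus $\GL_n(R)$ is generated by elementary and diagonal matrices. The ring $R$ and the group $W(R)$ are finitely generated, so the commutator relations show that $\GL_n(R)$ is finitely generated.

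If $n\geq4$, then Lemma~\ref{l;descent}(b) shows that $\Sigma_n(R)$ embeds in the direct limit. Hence $\Sigma_n(R)=\GL_n(R)$. The ring $R$ is finitely presented, so $\St_n(R)$ is a finitely presented group by \cite[Theorem 3]{KM}. So is $W(R)$, the wreath product of $\{\pm1\}\times M^\times$ with the symmetric group on $[n]$. Since $\GL_n(\Z)$ is finitely presented, $\Sigma_n(R)$ is obtained from $\St_n(R)\rtimes W(R)$ by adding finitely many relations. Therefore $\GL_n(R)$ is finitely presented.

Finally, $\GL_n(R)$ is not of type $FP_{n-1}$ for any $n\geq2$. For group rings this is Lemma~\ref{l;neg}. For free rings it follows from \cite{BMW}, because $\GL_n(R)$ retracts onto $\GL_n(\Z[t])$, which contains $\SL_n(\Z[t])$ with index $2$. In particular, $\GL_2(R)$ is not finitely generated and $\GL_3(R)$ is not finitely presented.

\section{Higher finiteness properties}

We have determined the finiteness length of $\GL_n(R)$ for $n=2,3,4$, where it equals $n-2$. For $n\geq5$ we have shown only that it lies between $2$ and $n-2$. Lemmas~\ref{l;frames} and~\ref{l;lattice} give information in all degrees, but the arguments of Sections~\ref{sec;cong} and~\ref{sec;twist} concern generators and relations alone. We expect the upper bound to be the true value.

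\begin{conjecture}
If $M$ is a free group or a free monoid of finite rank at least $2$, then $\GL_n(\Z M)$ is of type $F_{n-2}$ for every $n\geq2$.
\end{conjecture}

\end{document}
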